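\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{mathtools}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Ginzburg-Landau vortices of arbitrary degree]{Solutions of the Ginzburg-Landau equation with prescribed vortices of arbitrary degree}
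\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet problem for the Ginzburg-Landau equation in a simply connected planar domain. We prove that every nondegenerate critical point of the Bethuel-Brezis-H\'elein renormalized energy, with arbitrary nonzero integer degrees, is the limiting vortex configuration of a family of solutions. Earlier constructions required all degrees to be \(\pm1\). The proof uses Leray-Schauder degree and does not need the radial vortices to be nondegenerate. For generic boundary data on a star-shaped domain, the result determines all possible limits of solutions.
\end{abstract}

\maketitle

\section{Introduction}

Let \(\Omega\subset\R^2=\C\) be a smooth, bounded, simply connected domain, and let \(g:\partial\Omega\to S^1\) be smooth. As \(\eps\to0\), solutions of the Ginzburg-Landau problem
\begin{equation}\label{GL}
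\eps^2\Delta u+(1-|u|^2)u=0\quad\text{in }\Omega,\qquad u=g\quad\text{on }\partial\Omega,
\end{equation}
develop point vortices, whose positions are governed by a function of finitely many variables. To describe it, fix nonzero integers \(d_1,\dots,d_N\) with sum \(\deg g\), and let \(\mathcal C_N\) be the set of \(N\)-tuples \(b=(b_1,\dots,b_N)\) of distinct points of \(\Omega\). The canonical harmonic map is
\[
U_b(x)=e^{iH(x)}\prod_{j=1}^N\Big(\frac{x-b_j}{|x-b_j|}\Big)^{d_j},
\]
with \(H\) harmonic and \(U_b=g\) on \(\partial\Omega\). Near \(b_j\) we write \(U_b=e^{i(d_j\theta_j+H_j)}\), where \(\theta_j\) is the polar angle about \(b_j\). The renormalized energy
\[
\cW(b)=\lim_{s\to0}\Big(\frac12\int_{\Omega\setminus\bigcup B_s(b_j)}|\nabla U_b|^2-\pi\sum_jd_j^2\log\frac1s\Big)
\]
is smooth on \(\mathcal C_N\), and by \cite[Chapter VIII]{BBH} it satisfies
\begin{equation}\label{gradW}
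\nabla_{b_j}\cW(b)=2\pi d_j\nabla^\perp H_j(b_j),\qquad\nabla^\perp=(-\partial_2,\partial_1).
\end{equation}

Bethuel, Brezis and H\'elein \cite[Chapter X]{BBH} proved that, if \(\Omega\) is strictly star-shaped, every sequence of solutions with \(\eps\to0\) has a subsequence converging away from finitely many points to some \(U_b\), and that \(b\) is a critical point of \(\cW\). The degrees in this theorem need not be \(\pm1\). The converse question, namely whether a nondegenerate critical point of \(\cW\) is always reached in this way, also goes back to \cite{BBH}.

For degrees \(\pm1\) the answer is well known to be positive. Local minima were treated by Lin \cite{Lin} and del Pino-Felmer \cite{dPF}, saddle points by Lin-Lin \cite{LinLin}, and vortices of both signs by Pacard-Rivi\`ere \cite{PR} and del Pino-Kowalczyk-Musso \cite{dPKM}. These works depend on the minimality or the nondegeneracy of the degree-one solution of
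\begin{equation}\label{entire}
S(u):=\Delta u+(1-|u|^2)u=0\quad\text{in }\R^2.
\end{equation}
A sharp solvability theory for the linearization at this solution, intended for such constructions, was given by del Pino, Juneman and Musso \cite{dPJM}.

Equation (\ref{entire}) has a radial solution \(f_d(r)e^{id\theta}\) of every degree \(d\neq0\), with \(f_d\) increasing from \(0\) to \(1\) \cite{HH}. For \(|d|\geq2\) it is unstable, and its nondegeneracy is a delicate matter. The cases \(d=2,3\) were settled only recently by del Pino, Liu, Musso, Wei and Yang \cite{dPLMWY}, who also point out a gap in an earlier argument for general \(d\). A conditional, computer-assisted treatment of \(d=4\) appears in \cite{Rens}. As far as we know, the remaining degrees are open.

In this paper we answer the converse question for all degrees, by a method which needs no information on the kernel of the linearized operator.

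\begin{theorem}\label{main}
Let \(d_1,\dots,d_N\) be any nonzero integers with sum \(\deg g\). Let \(\cU\) be an open set with compact closure in \(\mathcal C_N\) such that \(\nabla\cW\neq0\) on \(\partial\cU\) and \(\deg(\nabla\cW,\cU,0)\neq0\). For every sufficiently small \(\eps>0\), there exist a solution \(u_\eps\) of (\ref{GL}) and a point \(b^\eps\in\cU\) such that:
\begin{enumerate}[(i)]
\item \(|u_\eps|>3/4\) outside the discs \(B_{R_0\eps}(b_j^\eps)\), and \(u_\eps\) has degree \(d_j\) on \(\partial B_{R_0\eps}(b_j^\eps)\), where \(R_0\) depends only on \(\max|d_j|\);
\item \(\nabla\cW(b^\eps)\to0\) as \(\eps\to0\), and \(u_\eps-U_{b^\eps}\to0\) uniformly on \(\overline\Omega\setminus\bigcup B_s(b_j^\eps)\) for each \(s>0\).
\end{enumerate}
In particular, for every nondegenerate critical point \(b\) of \(\cW\) there are solutions with \(u_\eps\to U_b\) locally uniformly in \(\overline\Omega\setminus\{b_1,\dots,b_N\}\).
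\end{theorem}

\begin{corollary}\label{cor}
Let \(d\neq0\). For every \(g\) of degree \(d\) and all small \(\eps\), problem (\ref{GL}) has a solution whose zeros lie in a single disc of radius \(R_0\eps\). Moreover, for a residual set of \(g\in C^\infty(\partial\Omega;S^1)\) of degree \(d\):
\begin{enumerate}[(i)]
\item if \(\Omega\) is strictly star-shaped, the limits of sequences of solutions with \(\eps\to0\) are exactly the maps \(U_b\) with \(\nabla\cW(b)=0\), where \(N\) and the degrees take all admissible values;
\item problem (\ref{GL}) has at least \(2^{|d|-1}\) solutions for all small \(\eps\).
\end{enumerate}
\end{corollary}

\begin{remark}
For arbitrary \(g\) with \(|d|\geq2\), topological methods give three solutions \cite{AB}, and indeed \(|d|+1\) solutions \cite{ZZ}. At the scale \(\eps\), the solutions of Theorem \ref{main} converge along subsequences to solutions of (\ref{entire}) of degree \(d_j\). We do not claim that these limits are radial.
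\end{remark}

The proof of Theorem \ref{main} deforms (\ref{GL}) into \(N\) separate problems on discs. These are invariant under a circle action, so only their radial solutions count towards the Leray-Schauder degree, whether they are degenerate or not. The difficulty is that a vortex of degree \(d_j\) could break up during the deformation into distant vortices of both signs. The following result excludes this. We denote by \(\cS_d\) the set of solutions of (\ref{entire}) with \(\int(1-|u|^2)^2<\infty\) and degree \(d\) at infinity.

\begin{proposition}\label{size}
For each \(d\neq0\), the diameter of \(\{|u|\leq3/4\}\) is bounded uniformly over \(u\in\cS_d\).
\end{proposition}

This cannot be seen at leading order, since the logarithmic interaction energy in the plane has many critical points. Ovchinnikov and Sigal \cite{OS} proposed to build solutions near them using the next term in the energy, of order \(R^{-2}\) in the separation \(R\). Esposito \cite{Esposito} and Kurzke \cite{Kurzke} showed that this term vanishes at equilibrium. We find a term of order \(R^{-4}\log R\) with a definite sign, produced by the Fourier mode \(2\) of the phase around each vortex. If the individual vortices are nonradial or degenerate, larger terms of unknown sign are present as well. However, those terms are subanalytic, and we show that they cannot cancel a logarithm. This last step is modelled on Sard theorems for asymptotic critical values, as in \cite{KOS}.

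Finally, the closest precedent for our method is the work of Chen, Liu, Wei and Yang \cite{CLWY}, who use Leray-Schauder degree to obtain a nonradial element of \(\cS_8\cup\cS_9\). They prove compactness, through an expansion of the potential energy, in a class with symmetry and positivity conditions where the separating vortices have degrees \(\pm1\). Their theorem shows that nonradial vortices must be allowed for in Proposition \ref{size}.

Sections \ref{sec:prelim}--\ref{sec:size} establish Proposition \ref{size}. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec:degree}.

\section{Preliminaries}\label{sec:prelim}

We write \(a\cdot b\) for the Euclidean product and \(\langle\cdot,\cdot\rangle\) for the real \(L^2\) product. We use the following results of Brezis, Merle and Rivi\`ere \cite[Theorem 1 and Proposition 1]{BMR}. A solution of (\ref{entire}) with \(\int(1-|u|^2)^2<\infty\) satisfies \(|u|\leq1\) and \(|u|\to1\) at infinity, so it belongs to some \(\cS_d\). If \(\vp\) denotes its phase, then
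\begin{equation}\label{bmr}
\int_{\R^2}(1-|u|^2)^2=2\pi d^2,\qquad\nabla(\vp-d\theta)\in L^2\text{ near infinity}.
\end{equation}
In particular \(\cS_0\) consists of constants. By elliptic estimates, each derivative of \(u\) is bounded by a universal constant.

Where a solution of \(S(u)=0\) does not vanish, we write \(u=\rho e^{i\vp}\) and \(\rho=e^\eta\). Then
\begin{equation}\label{polar}
\Delta\vp+2\nabla\eta\cdot\nabla\vp=0,\qquad
E(\eta,\vp):=\Delta\eta+|\nabla\eta|^2-|\nabla\vp|^2+1-e^{2\eta}=0.
\end{equation}
The current and the stress tensor
\[
J(u)=\im(\overline u\nabla u),\qquad T(u)=(\partial_lu\cdot\partial_mu)_{l,m}-\big(\tfrac12|\nabla u|^2+\tfrac14(1-|u|^2)^2\big)\mathrm{Id}
\]
are divergence free. We set \(T_0(p)=p\otimes p-\frac12|p|^2\mathrm{Id}\). If \(h\) is harmonic in \(\overline{B_s}\), then shrinking the circle gives
\begin{equation}\label{force}
\int_{\partial B_s}T_0\big(\nabla(d\theta+h)\big)\nu=2\pi d\,\nabla^\perp h(0).
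\end{equation}

The next estimate goes back to \cite{BBH93}. We recall the argument.

\begin{lemma}\label{interior}
Suppose that \(S(u)=0\) and \(1/2\leq|u|\leq1\) in \(B_s\), \(s\geq1\), and that \(\int_{B_s}|\nabla\vp|^2\leq M\). Then \(s|\nabla^{n+1}\vp|+s^2|\nabla^n\eta|\leq C_{n,M}s^{-n}\) in \(B_{s/2}\) for all \(n\geq0\).
\end{lemma}

\begin{proof}
Only large \(s\) matters. Rescale to \(B_1\), and put \(\eps=1/s\) and \(y=\eps^{-2}(1-\rho)\). Then
\[
\dv(\rho^2\nabla\vp)=0,\qquad-\eps^2\Delta y+\rho(1+\rho)y=\rho|\nabla\vp|^2.
\]
All the bounds which follow are interior bounds. Meyers' estimate bounds \(\nabla\vp\) in \(L^p\) for some \(p>2\). Comparison with the kernel of \(\frac34-\eps^2\Delta\) gives \(1-\rho\leq C\eps^{2-4/p}\). Hence \(\rho\to1\) uniformly, so \(\nabla\vp\), and then \(y\), are bounded in every \(L^p\), \(p<\infty\). If \(\nabla\vp\) and \(y\) are bounded in every \(W^{n,p}\), then so is \(\Delta\rho\). The first equation then bounds \(\nabla\vp\) in \(W^{n+1,p}\), and the second, differentiated \(n+1\) times, bounds \(y\) in \(W^{n+1,p}\). The lemma follows by induction.
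\end{proof}

Near infinity, \(w=\cO(r^{-\tau})\) means that \(\nabla^nw=O(r^{-\tau-n})\) for every \(n\). We use a standard fact about the Laplacian outside a disc. If \(\tau>-1\) is not an integer, \(\Delta w=O(r^{-\tau-2})\) and \(\nabla w\to0\), then
\begin{equation}\label{poisson}
w=c\log r+\im\sum_{0\leq m<\tau}q_mx^{-m}+O(r^{-\tau}),
\end{equation}
and the gradient of the remainder is \(O(r^{-\tau-1})\). The same holds with \(\cO\) in place of \(O\).

\section{Linear theory at an entire solution}\label{sec:linear}

In this section we embed an arbitrary \(v=e^{\eta+i\vp}\in\cS_d\), \(d\neq0\), in a finite-dimensional analytic family of approximate solutions. We write \(p=d\nabla\theta\).

We first claim that, after a translation and a constant change of phase,
\begin{equation}\label{normal}
\vp=d\theta+\im(q_2x^{-2}+q_3x^{-3})+\cO(r^{-4}),\qquad\eta=-\frac{d^2}{2r^2}+\cO(r^{-4})
\end{equation}
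for some \(q_2,q_3\in\C\). Indeed, (\ref{bmr}) and Lemma \ref{interior} give \(\nabla\vp=\cO(r^{-1})\) and \(\eta=\cO(r^{-2})\), so \(\Delta\vp=\cO(r^{-4})\). Apply (\ref{poisson}) to \(\vp-d\theta\) with \(\tau=3/2\). We have \(c=0\) by (\ref{bmr}), and the symmetries remove \(q_0\) and \(q_1\). Now (\ref{polar}) gives \(\eta=-d^2/(2r^2)+\cO(r^{-7/2})\) and \(\Delta\vp=\cO(r^{-11/2})\). This yields the expansion of \(\vp\) with remainder \(\cO(r^{-7/2})\). Substituting once more, we find that \(\Delta\vp\) is a multiple of \(r^{-4}\im(q_2x^{-2})\) up to \(\cO(r^{-7})\). Since \(\Delta(r^{-2}x^{-2})=12r^{-4}x^{-2}\), the claim follows.

Let \(L_v\) be the linearization of \(S\) at \(v\). As in \cite{PR,dPJM}, we write \(z=v(z_1+iz_2)\) near infinity, with \(z_1,z_2\) real. Then
\begin{equation}\label{lin}
\begin{aligned}
\re(L_vz/v)&=\Delta z_1+2\nabla\eta\cdot\nabla z_1-2\rho^2z_1-2\nabla\vp\cdot\nabla z_2,\\
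\im(L_vz/v)&=\Delta z_2+2\nabla\eta\cdot\nabla z_2+2\nabla\vp\cdot\nabla z_1.
\end{aligned}
\end{equation}
A dot will always denote a directional derivative with respect to parameters.

\begin{proposition}\label{family}
Let \(v\in\cS_d\) satisfy (\ref{normal}). There exist \(r_0>0\), a finite-dimensional real space \(\cN\subset C_c^\infty(B_{r_0};\C)\), and a smooth family \(v_k\) with \(v_0=v\), defined for \(k\) near \(0\) in a Euclidean space, with the following properties.
\begin{enumerate}[(i)]
\item \(S(v_k)\in\cN\), and \(v_k\) satisfies (\ref{normal}) uniformly in \(k\), with real analytic \(q_2(k)\), \(q_3(k)\). There is a real analytic function \(\cF(k)\) with \(\dot\cF=-\langle S(v_k),\dot v_k\rangle\).
\item For \(|\dot k|\leq1\) we have \(\dot\vp=\im(\dot q_2x^{-2}+\dot q_3x^{-3})+O(r^{-4})\), and the remainder has gradient \(O(r^{-5})\). Moreover \(\dot\eta=-p\cdot\nabla\dot\vp+O(r^{-5})\) and \(\nabla\dot\eta=O(r^{-5})\).
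\item If \(u_n\to v\) in \(C^1_{\rm loc}\), then for large \(n\) there are \((k_n,a_n,\gamma_n)\to0\) such that \(e^{-i\gamma_n}u_n(a_n+\cdot)-v_{k_n}\perp\cN\).
\item Suppose that \(L_vz\in\cN\), \(z\perp\cN\), \(z_1\) is bounded, \(\nabla z_2\to0\), and \(\int_{\partial B_r}\partial_rz_2\to0\) as \(r\to\infty\). Then \(z=0\).
\end{enumerate}
\end{proposition}

To set up the proof, take \(r_0\) large. Let \(Y\) and \(X\) be the Banach spaces with norms
\[
\|h\|_Y=\sup_x(1+|x|)^{11/2}\|h\|_{C^{0,1/2}(B_1(x))},\quad
\|z\|_X=\sup_x(1+|x|)^{7/2}\|z\|_{C^{2,1/2}(B_1(x))}+\|L_vz\|_Y.
\]
For \(q=(q_2,q_3)\in\C^2\), let \(\Theta_q\) be the function \((i-p\cdot\nabla)\im(q_2x^{-2}+q_3x^{-3})\), multiplied by a fixed cutoff which vanishes in \(B_{r_0}\) and equals one near infinity. By (\ref{normal}) and (\ref{lin}), \(L_v(v\Theta_q)=\cO(r^{-6})\). We put
\[
\widehat X=X\oplus\{v\Theta_q:q\in\C^2\},\qquad K_0=\operatorname{span}_\R\{iv,\partial_1v,\partial_2v\}.
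\]
The behaviour at infinity shows that \(\dim K_0=3\) and \(\widehat X\cap K_0=\{0\}\).

\begin{lemma}\label{decay}
Suppose that \(L_vz\in Y\), \(z_1\) is bounded and \(\nabla z_2\to0\). Then \(\nabla z_2=c\nabla\log r+O(r^{-3/2})\) for some \(c\), and if \(c=0\) then \(z\in\widehat X\oplus K_0\). If \(z\in X\), then \(\nabla z_2=O(r^{-9/2})\) and \(|z_1|+|\nabla z_1|=O(r^{-11/2})\).
\end{lemma}

\begin{proof}
Suppose that \(\nabla z_2=O(r^{-\tau})\) with \(0\leq\tau\leq9/2\). A barrier in the first line of (\ref{lin}) gives \(|z_1|+|\nabla z_1|=O(r^{-\tau-1})\). The second line then gives \(\Delta z_2=O(r^{-\tau-2}+r^{-11/2})\).

Starting from \(\tau=0\), we deduce from (\ref{poisson}) that \(\tau=1/2\) is admissible, and this proves the first assertion. If \(c=0\), we continue with \(\tau=3/2,5/2,7/2,9/2\). Before each step we subtract from \(z\) the element of \(K_0\), or the function \(v\Theta_q\), which removes the new harmonic term in (\ref{poisson}). What remains belongs to \(X\) by Schauder estimates and satisfies the stated bounds. If \(z\in X\), nothing is subtracted.
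\end{proof}

\begin{proof}[Proof of Proposition \ref{family}]
Let \(\cH\) be the Hilbert space of functions with
\[
\|z\|_{\cH}^2=\|z\|^2_{H^1(B_{2r_0})}+\int_{r>r_0}\big(|\nabla z_1|^2+z_1^2+|\nabla z_2|^2\big)<\infty.
\]
Logarithmic cutoffs show that \(C_c^\infty\) is dense in \(\cH\). By the logarithmic Hardy inequality, elements of \(Y\) define bounded functionals on \(\cH\). For \(z\) compactly supported in \(\{r>r_0\}\),
\[
-\langle L_vz,z\rangle=\int\rho^2\big(|\nabla z_1|^2+|\nabla z_2|^2+2\rho^2z_1^2+4z_1\nabla\vp\cdot\nabla z_2\big),
\]
which is coercive when \(r_0\) is large. Using a partition of unity, we see that \(-L_v\) defines a bounded symmetric form on \(\cH\) which is coercive up to a compact term. Its kernel \(K\supset K_0\) is therefore finite-dimensional, and for \(h\in Y\) the equation \(L_vz=h\) is solvable in \(\cH\) exactly when \(h\perp K\). By local estimates and Lemma \ref{decay}, the solutions belong to \(\widehat X\oplus K_0\subset\cH\).

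Fix a nonzero function \(0\leq\chi_0\in C_c^\infty(B_{r_0})\) and set \(\cN=\chi_0K\). By unique continuation, \(\int\chi_0|z|^2\) is positive definite on \(K\). Consequently \(L_v\widehat X+\cN=Y\), any \(z\in\cH\) with \(L_vz\in\cN\) lies in \(K\), and \(K\cap\cN^\perp=\{0\}\). Together with Lemma \ref{decay}, this proves (iv).

The map
\[
(z,q,\zeta)\mapsto S\big((v+z)e^{\Theta_q}\big)-\zeta
\]
is analytic from \(X\times\C^2\times\cN\) to \(Y\). Indeed \(S(ve^{\Theta_q})=\cO(r^{-6})\). Each remaining term other than \(e^{\Theta_q}L_vz-\zeta\) is at least quadratic in \(z\), or contains \(z\) or \(\nabla z\) multiplied by a factor \(\cO(r^{-3})\). The differential at the origin is onto, and its kernel has dimension \(\dim K-3\). The analytic implicit function theorem provides the family \(v_k=(v+z(k))e^{\Theta_{q(k)}}\).

For small \(k\) we have \(1/2\leq|v_k|\leq1\) outside \(B_{r_0}\), so the derivation of (\ref{normal}) applies uniformly. The coefficients are those of \(v\) plus \(q(k)\). The analytic one-form \(-\langle S(v_k),\dot v_k\rangle\) is closed, because it is the uniform limit as \(r\to\infty\) of the differential of the Ginzburg-Landau energy of \(v_k\) in \(B_r\). This proves (i).

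The proof of Lemma \ref{decay} uses the equation only near infinity, so it applies at \(v_k\) to \(\dot v_k-v_k\Theta_{\dot q}\). This gives the statements about \(\dot\eta\). It also shows that \(\Delta\dot\vp\) is a multiple of \(r^{-4}\im(\dot q_2x^{-2})\) up to \(O(r^{-13/2})\), and (ii) follows from (\ref{poisson}).

Lastly, project \(e^{-i\gamma}v(a+\cdot)-v_k\) orthogonally onto \(\cN\). The differential in \((k,a,\gamma)\) at the origin is the projection of \(K=(K\cap\widehat X)\oplus K_0\) onto \(\cN\), which is invertible. This proves (iii).
\end{proof}

\section{Widely separated vortices}\label{sec:sep}

Here we derive the finite-dimensional equation which a sequence violating Proposition \ref{size} would have to satisfy. For distinct points \(a_1,\dots,a_N\in\C\) with degrees \(d_j\), let \(R=R(a)=\min_{j\neq l}|a_j-a_l|\). The phase induced near \(a_j\) by the other points is
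\begin{equation}\label{hj}
h_j(x)=\sum_{l\neq j}d_l\im\log\Big(1+\frac{x}{a_j-a_l}\Big)=\im\sum_{m\geq1}s_{jm}x^m,\qquad|x|<R,
\end{equation}
where \(s_{jm}=\frac{(-1)^{m-1}}m\sum_{l\neq j}d_l(a_j-a_l)^{-m}\). Suppose that each point carries a family as in Proposition \ref{family}, with parameter \(k_j\). For \(y=(k,a)\) we define
\begin{align*}
\cA(y)&=-\pi\sum_{j\neq l}d_jd_l\log|a_j-a_l|+\sum_j\cF_j(k_j)+2\pi\sum_j\sum_{m=2}^3m\re\big(q_{jm}(k_j)s_{jm}(a)\big),\\
\cB(y)&=18\pi\sum_jd_j^4|s_{j2}(a)|^2,
\end{align*}
and we measure a tangent vector at \(y\) by
\[
\|\dot y\|=|\dot k|+\max_{j\neq l}\frac{|\dot a_j-\dot a_l|}{|a_j-a_l|}+R^3\max_j|\dot s_{j1}|.
\]

\begin{proposition}\label{reduced}
Let \(u_n\in\cS_d\), and suppose that the diameter of \(\{|u_n|\leq3/4\}\) tends to infinity. Along a subsequence, there exist \(N\geq2\) fixed families with nonzero degrees \(d_j\), a constant \(C\), and points \(y_n=(k^n,a^n)\) with \(k^n\to0\) and \(R(a^n)\to\infty\), such that at \(y=y_n\)
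\begin{equation}\label{redeq}
\max_j|s_{j1}|\leq CR^{-3},\qquad|\dot\cA-(\log R)\dot\cB|\leq CR^{-4}\|\dot y\|\quad\text{for all }\dot y.
\end{equation}
\end{proposition}

We compare \(u_n\) with a superposition of entire solutions in Subsection \ref{sub:dec}. The derivatives in \(k\) and in \(a\) are computed in Subsections \ref{sub:k} and \ref{sub:a}. All constants are independent of \(n\), and the ratios of the distances \(|a_j-a_l|\) are not assumed to be bounded.

\subsection{Decomposition of the solution}\label{sub:dec}

Among all subsequences, choose a largest collection of mutually diverging sequences \(a_1^n,\dots,a_N^n\) for which each \(u_n(a_j^n+\cdot)\) has a nonconstant local limit. By (\ref{bmr}) and Fatou's lemma, the limits lie in \(\cS_{d_j}\) with \(d_j\neq0\), and \(N\leq d^2\). The hypothesis gives \(N\geq2\).

We normalize the limits as in (\ref{normal}), apply Proposition \ref{family}(iii), and drop the index \(n\). This yields points \(a_j\), phases \(\gamma_j\), and members \(v_j\) of the \(N\) families, with parameters \(k_j\to0\), such that
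\begin{equation}\label{wj}
w_j:=e^{-i\gamma_j}u(a_j+\cdot)-v_j\perp\cN_j,\qquad w_j\to0\text{ in }C^\infty_{\rm loc}.
\end{equation}
By maximality, we can enlarge \(r_0\) so that \(|u|\geq1/2\) outside the discs \(B_{r_0/2}(a_j)\). In particular \(\sum d_j=d\). Put
\[
D=\R^2\setminus\bigcup_jB_{r_0}(a_j),\qquad\delta(x)=1+\min_j|x-a_j|,\qquad\vp_0=\sum_jd_j\arg(x-a_j).
\]
In this section the symbol \(\cO\) means that each derivative gains a factor \(\delta^{-1}\). In \(D\) we write \(u=e^{\eta+i\vp}\), \(v_j(\cdot-a_j)=e^{\eta_j+i\vp_j}\), and
\[
G=(1-e^{2\eta})\nabla\vp,\qquad G_j=(1-e^{2\eta_j})\nabla\vp_j.
\]
The currents \(\nabla\vp-G\) and \(\nabla\vp_j-G_j\) are divergence free in \(D\), with zero flux through each boundary circle. For \(v_j\) this is seen by computing the flux at infinity with (\ref{normal}).

The function \(\vartheta=\vp-\vp_0\) is single valued, and \(\nabla\vartheta\in L^2(D)\) by (\ref{bmr}). Testing \(\dv(\nabla\vartheta-G)=0\) with \(\vartheta\) gives \(\int_D(\nabla\vartheta-G)\cdot\nabla\vartheta=O(1)\). Since \(\|G\|_{L^2}\leq C\) by (\ref{bmr}), we get \(\|\nabla\vartheta\|_{L^2}\leq C\). Lemma \ref{interior} now shows that
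\begin{equation}\label{rough}
\nabla\vp=\cO(\delta^{-1}),\qquad\eta=\cO(\delta^{-2})\quad\text{in }D.
\end{equation}
To improve on this, we introduce
\[
\vp^*=\sum_j\vp_j,\qquad\eta^*=\sum_j\eta_j-\sum_{j<l}\nabla\vp_j\cdot\nabla\vp_l,\qquad\psi=\vp-\vp^*,\qquad\xi=\eta-\eta^*.
\]

\begin{lemma}\label{close}
We have \(\nabla\psi=\cO(R^{-2}\delta^{-1})\) and \(\xi=\cO(R^{-2}\delta^{-2})\) in \(D\). Moreover \(w_j=O(R^{-2})\) in \(C^2(B_{2r_0})\), and \(s_{j1}=O(R^{-3})\).
\end{lemma}

\begin{proof}
Let \(\mu=R^{-2}+\max|s_{j1}|\). We first check that
\begin{equation}\label{resid}
E(\eta^*,\vp^*)=\cO(\mu\delta^{-2}),\qquad(1-e^{2\eta^*})\nabla\vp^*-\sum_jG_j=\cO(\mu\delta^{-1}).
\end{equation}
For \(\delta\geq R/4\) these quantities are \(\cO(\delta^{-4})\) and \(\cO(\delta^{-3})\), which suffices. For \(r=|x-a_j|\leq R/2\), the field \(V=\sum_{l\neq j}\nabla\vp_l=\nabla h_j+\cO(R^{-3})\) is both \(\cO(\mu r)\) and \(\cO(R^{-1})\). Hence
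\begin{equation}\label{t}
t:=\eta^*-\eta_j=-\nabla\vp_j\cdot V-\tfrac12|V|^2+\cO(R^{-4})
\end{equation}
is both \(\cO(\mu)\) and \(\cO(r^{-2})\). This gives the second estimate in (\ref{resid}). The first follows from
\[
E(\eta^*,\vp^*)=\Delta t+\nabla(2\eta_j+t)\cdot\nabla t+2t-e^{2\eta_j}(e^{2t}-1)+\cO(R^{-4}).
\]

By (\ref{polar}), (\ref{rough}) and (\ref{resid}), we have in \(D\)
\begin{equation}\label{system}
\begin{aligned}
\Delta\psi&=\dv\Big(G-\sum_jG_j\Big)=\dv\big(\cO(\mu\delta^{-1})+\cO(\delta^{-2})\nabla\psi+\cO(\delta^{-1})\xi\big),\\
(2-\Delta)\xi&=\cO(\mu\delta^{-2})+\cO(\delta^{-1})\nabla\psi+\cO(\delta^{-2})\xi+\dv\big(\cO(\delta^{-3})\xi\big).
\end{aligned}
\end{equation}
Let \(\|f\|_\tau=\sup_x\delta(x)^\tau\|f(x+\delta(x)\,\cdot)\|_{C^{3,1/2}(B_{1/4})}\). The order \(3\) may be replaced below by any larger one. On \(\R^2\), the operator \(\nabla\Delta^{-1}\dv\) is bounded for \(\|\cdot\|_1\), uniformly in \(a\). Indeed, Schauder estimates control its local part, and the inequality \(\int_{B_s(x)}\delta^{-1}\leq CNs\) controls the rest. The operators \((2-\Delta)^{-1}\) and \((2-\Delta)^{-1}\dv\) are bounded for \(\|\cdot\|_2\), since their kernels are integrable and decay exponentially.

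For a large constant \(M\), let \(m=\max_j\|w_j\|_{C^6(B_{2M})}\). We extend \(\psi\), \(\xi\) and the data in (\ref{system}) into the discs. This creates errors supported in the discs, of size \(O(m+\mu)\). In the first equation each error has integral zero, because the currents have no flux. It is therefore the divergence of a compactly supported field of the same size. Inverting the two operators, we obtain
\[
\|\nabla\psi\|_1+\|\xi\|_2\leq C\big(m+\mu+\|\nabla\psi\|_{-1}+\|\xi\|_0\big).
\]
The left-hand side is finite by (\ref{rough}). The last two norms are at most \(CM^{-2}\) times the left-hand side plus \(C_M(m+\mu)\). Fixing \(M\) large, we conclude that
\begin{equation}\label{mbound}
\|\nabla\psi\|_1+\|\xi\|_2\leq C(m+\mu).
\end{equation}

Suppose that \(\mu/m\to0\) along a subsequence, and choose \(j\) attaining the maximum in \(m\). By (\ref{mbound}), \(w_j/m\) is bounded in \(C^2_{\rm loc}(\R^2)\). Since \(S(v_j+w_j)=0\), the functions \(S(v_j)/m\) are bounded in \(\cN_j\). By elliptic estimates, a subsequence of \(w_j/m\) converges in \(C^\infty_{\rm loc}\) to some \(z\neq0\). If \(v\) denotes the limit of \(v_j\), then \(L_vz\in\cN_j\) and \(z\perp\cN_j\). Estimate (\ref{mbound}) gives \(z_1=O(r^{-2})\) and \(\nabla z_2=O(r^{-1})\). The linearized current has no flux through large circles, so \(\int_{\partial B_r}\partial_rz_2\to0\). This contradicts Proposition \ref{family}(iv). Hence \(m\leq C\mu\).

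On \(\partial B_{R/4}(a_j)\) we now have \(\nabla\vartheta=O(\mu/R)\), and so \(T(u)=T_0(\nabla\vp_0)+O(\mu R^{-2})\). As \(\dv T(u)=0\), formula (\ref{force}) gives \(|s_{j1}|\leq C\mu/R\). Thus \(\mu\leq2R^{-2}\) for large \(n\), and the lemma follows.
\end{proof}

We record what this gives in the annulus \(A_j=\{r_0<r<\ell\}\) centred at \(a_j\), where \(\ell=R/(12(N+1))\). When working in \(A_j\) we take \(a_j\) as the origin, and we drop the index \(j\) from \(d_j\), \(h_j\), \(s_{jm}\) and \(q_{jm}\). Set
\[
\alpha(\theta)=\im(s_2e^{2i\theta}),\quad\omega=\frac1r+\frac rR,\quad\widehat\eta=\eta-\eta_j,\quad\widehat\vp=\vp-\gamma_j-\vp_j=h+\widehat\psi,
\]
choosing the branch for which \(\widehat\vp\) is small on \(r=r_0\). Lemma \ref{close} and (\ref{t}) give
\begin{equation}\label{neck}
\nabla h=\nabla(r^2\alpha)+\cO(R^{-2}r\omega),\quad\nabla\widehat\psi=\cO(R^{-2}r^{-1}),\quad\widehat\eta=-d\alpha'+\cO(R^{-2}\omega).
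\end{equation}
Two observations will be used to discard terms. First, \(\int_{A_j}r^{-2}\omega\,dx\leq C\). Second, a product of three functions of angular mode \(2\) changes sign under rotation by \(\pi/2\), so it has mean zero on circles.

\subsection{Variation of the cores}\label{sub:k}

\begin{lemma}\label{kvar}
For each \(j\) and \(|\dot k_j|\leq1\),
\[
\dot\cF_j+2\pi\sum_{m=2}^3m\re(\dot q_{jm}s_{jm})=O(R^{-4}).
\]
\end{lemma}

\begin{proof}
Write \(P=(\eta,\vp)\) and \(P_j=(\eta_j,\vp_j)\). The energy density and its momentum are
\[
e(P)=\tfrac12e^{2\eta}|\nabla P|^2+\tfrac14(1-e^{2\eta})^2,\qquad\Pi(P)=e^{2\eta}\nabla P.
\]
Summing over the two components of \(P\), we define in \(A_j\) the vector field
\[
Z=\big(\Pi(P)-\Pi(P_j)\big)\dot P_j-\big(\Pi(P_j)\big)^{\textstyle\cdot}\,(P-P_j).
\]
Both \(P\) and \(P_j\) solve the Euler-Lagrange equations in \(A_j\), and \(\dot P_j\) solves their linearization. Therefore
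\[
\dv Z=De(P)[\dot P_j]-De(P_j)[\dot P_j]-D^2e(P_j)[\dot P_j,P-P_j],
\]
where
\[
De(P)[\dot P_j]=e^{2\eta}\big\{\nabla\eta\cdot\nabla\dot\eta_j+\nabla\vp\cdot\nabla\dot\vp_j+\dot\eta_j(|\nabla P|^2-1+e^{2\eta})\big\}.
\]
By (\ref{neck}) and Proposition \ref{family}(ii),
\[
\dv Z=2\widehat\eta\,\nabla\widehat\vp\cdot\nabla\dot\vp_j+\dot\eta_j|\nabla\widehat\vp|^2+O(R^{-4}r^{-4}).
\]
Up to \(O(R^{-4}r^{-2}\omega)\), this is a sum of products of three functions of mode \(2\). Thus the fluxes of \(Z\) through \(r=r_0\) and \(r=\ell\) agree up to \(O(R^{-4})\).

On \(r=r_0\), returning to Cartesian components gives \(Z\cdot\nu=\partial_rw_j\cdot\dot v_j-\partial_r\dot v_j\cdot w_j+O(R^{-4})\). Up to \(O(R^{-4})\), the flux is therefore
\[
\int_{B_{r_0}}\big(L_{v_j}w_j\cdot\dot v_j-L_{v_j}\dot v_j\cdot w_j\big)=\dot\cF_j+O(R^{-4}).
\]
Here we used \(L_{v_j}w_j=-S(v_j)+O(R^{-4})\), \(L_{v_j}\dot v_j\in\cN_j\) and (\ref{wj}).

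On \(r=\ell\) the terms involving \(\eta\)-components are \(O(R^{-7})\). The mean of \(\widehat\psi\) does not contribute, since the currents of the family have no flux, and the oscillation of \(\widehat\psi\) is \(O(R^{-2})\). Up to \(O(R^{-4})\), the flux is therefore
\[
\int_{\partial B_\ell}(\dot\vp_j\partial_rh-h\partial_r\dot\vp_j)=-2\pi\sum_{m=2}^3m\re(\dot q_ms_m)+O(R^{-4}).\qedhere
\]
\end{proof}

\subsection{Variation of the positions}\label{sub:a}

Now let \(\dot k=0\) and \(\|\dot y\|\leq1\). We put
\[
\cW_0(a)=-\pi\sum_{j\neq l}d_jd_l\log|a_j-a_l|,\qquad I(a)=\frac14\int_D|\nabla\vp_0|^4,
\]
where \(D\) moves with \(a\). The following lemma is a quantitative form of the cancellation found in \cite{Esposito,Kurzke}.

\begin{lemma}\label{quartic}
We have \(\dot I=O(R^{-4})\).
\end{lemma}

\begin{proof}
Let \(f=\sum d_j/(x-a_j)\), so that \(|\nabla\vp_0|=|f|\). With \(c_j=2d_js_{j1}\), which sum to zero, we have
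\[
f^2=\sum_j\Big(\frac{d_j^2}{(x-a_j)^2}+\frac{c_j}{x-a_j}\Big)=\partial\Xi,\qquad\Xi=\sum_j\Big(c_j\log|x-a_j|^2-\frac{d_j^2}{x-a_j}\Big),
\]
where \(\partial\) is the complex derivative. Let \(F_j\) be the regular part of \(f^2\) at \(a_j\). Applying Stokes' theorem to \(|f|^4=\partial(\Xi\overline{f^2})\) gives
\begin{align*}
4I={}&\sum_j\Big(\frac{\pi d_j^4}{r_0^2}-2\pi|c_j|^2\log r_0-\int_{B_{r_0}(a_j)}|F_j|^2\Big)\\
&+2\pi\re\sum_{j\neq l}\overline c_j\Big(\frac{d_l^2}{a_j-a_l}-c_l\log|a_j-a_l|\Big).
\end{align*}
At our point \(c_j,\dot c_j=O(R^{-3})\), while \(F_j(a_j+\cdot)\) and its variation are \(O(R^{-2})\). It thus suffices to show that \(\sum_{l\neq j}c_l\log|a_j-a_l|=O(R^{-1})\). The function \(\gamma(x)=\log\max(R,|x-a_j|)\) is \(R^{-1}\)-Lipschitz, so
\[
\sum_lc_l\gamma(a_l)=2\sum_{l<l'}d_ld_{l'}\frac{\gamma(a_l)-\gamma(a_{l'})}{a_l-a_{l'}}=O(R^{-1}).
\]
The term \(l=j\) on the left is \(O(R^{-3}\log R)\), which completes the proof.
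\end{proof}

The logarithm in (\ref{redeq}) comes from the next computation. Let \(\Gamma(V)=|V|^2V\) for \(V\in\R^2\).

\begin{lemma}\label{log}
For each \(j\),
\[
\int_{A_j}\big(G-G_j-\Gamma(\nabla\vp_0)\big)\cdot\nabla\dot h_j=36\pi d_j^4\re(\overline s_{j2}\dot s_{j2})\log R+O(R^{-4}).
\]
\end{lemma}

\begin{proof}
In \(A_j\) we have \(\nabla\vp_0=p+\nabla h\) with \(p=d\nabla\theta\), and \(\nabla\dot h=\nabla(r^2\dot\alpha)+O(R^{-2}r\omega)\). We may add \(\Gamma(p)\) to the first factor, since \(\Gamma(p)\cdot\nabla\dot h\) has mean zero on circles. By (\ref{polar}),
\[
G=\Gamma(\nabla\vp)-(\Delta\eta+|\nabla\eta|^2)\nabla\vp,
\]
and likewise for \(G_j\). Expanding with (\ref{normal}) and (\ref{neck}), we find
\begin{align*}
G-G_j-\Gamma(p+\nabla h)+\Gamma(p)={}&\Gamma'(p)\nabla\widehat\psi+\Gamma''(p)\big[\nabla\im(q_2x^{-2}),\nabla(r^2\alpha)\big]\\
&-\frac{4d\alpha'}{r^2}\,p+\frac{2d^2}{r^4}\nabla(r^2\alpha)+O(R^{-2}r^{-3}\omega).
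\end{align*}
The third and fourth terms are the leading parts of \(-(\Delta\widehat\eta)p\) and \(-(\Delta\eta_j)\nabla h\). All four terms are \(O(R^{-2}r^{-3})\), so we may replace \(\dot h\) by \(r^2\dot\alpha\).

The second term then produces products of three functions of mode \(2\), and contributes nothing. The third and fourth produce \(d^2r^{-2}(8\alpha\dot\alpha-2\alpha'\dot\alpha')\), whose mean on circles vanishes because \(\alpha''=-4\alpha\).

In the polar frame \(\Gamma'(p)=d^2r^{-2}\operatorname{diag}(1,3)\). Hence \(\dv(\Gamma'(p)\nabla(r^2\dot\alpha))=-12d^2\dot\alpha/r^2\). After an integration by parts, the first term gives
\begin{equation}\label{first}
12d^2\int_{A_j}\frac{\widehat\psi\,\dot\alpha}{r^2}\,dx+O(R^{-4}).
\end{equation}
To bound the boundary terms, we used that \(\dot\alpha\) has mean zero and that \(\widehat\psi\) has oscillation \(O(R^{-2})\) on circles. The first equation in (\ref{polar}) gives
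\[
\Delta\widehat\psi=-2\nabla\widehat\eta\cdot\nabla\vp-2\nabla\eta_j\cdot\nabla\widehat\vp=-\frac{12d^2\alpha}{r^2}+O(R^{-2}r^{-2}\omega).
\]
Therefore \(\beta(r)=\int_0^{2\pi}(\widehat\psi-3d^2\alpha)\dot\alpha\,d\theta\) satisfies
\[
\beta''+\frac{\beta'}r-\frac{4\beta}{r^2}=O(R^{-4}r^{-2}\omega),\qquad|\beta(r_0)|+|\beta(\ell)|\leq CR^{-4}.
\]
The same operator maps \(\omega\) to \(-3\omega/r^2\), so \(|\beta|\leq CR^{-4}\omega\) by the maximum principle. Thus (\ref{first}) equals \(36d^4\log R\int_0^{2\pi}\alpha\dot\alpha\,d\theta+O(R^{-4})\). The last integral is \(\pi\re(\overline s_2\dot s_2)\).
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduced}]
By Lemmas \ref{close} and \ref{kvar}, only the variations with \(\dot k=0\) and \(\|\dot y\|\leq1\) remain. We first construct a smooth vector field \(\mathbf X\), constant near infinity, such that
\begin{equation}\label{X}
\mathbf X=\dot a_j\text{ in }B_\ell(a_j),\qquad|\nabla\mathbf X|\leq C,\qquad\int|\nabla\mathbf X|\,\delta^{-2}\leq C.
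\end{equation}
For \(j\geq2\) let \(R_j=\min_{l<j}|a_j-a_l|\). Divide \(\{R_j/4<|x-a_j|<R_j/2\}\) into \(N+1\) annuli of equal width. One of them contains no \(a_l\). Let \(\chi_j\) be a radial cutoff which passes from \(1\) to \(0\) across the middle third of this annulus. Put \(\mathbf X_1=\dot a_1\) and \(\mathbf X_j=\mathbf X_{j-1}+(\dot a_j-\mathbf X_{j-1}(a_j))\chi_j\). By induction the coefficient of \(\chi_j\) is \(O(R_j)\), and \(\mathbf X=\mathbf X_N\) satisfies (\ref{X}).

Next define
\[
\zeta=\dot\vp_0+\mathbf X\cdot\nabla\vp_0=\im\sum_jd_j\frac{\mathbf X-\dot a_j}{x-a_j}.
\]
Then \(\nabla\zeta=O(\delta^{-1})\), \(\zeta=\dot h_j+\text{const}\) in \(B_\ell(a_j)\), and \(\zeta\) is harmonic and \(O(|x|^{-1})\) near infinity. None of the integrations by parts below has a contribution from infinity.

On the support of \(\nabla\mathbf X\) we have \(\delta\geq\ell\), so \(\nabla\vartheta=O(R^{-2}\delta^{-1})\) by Lemma \ref{close}. With \(T_2(V)=-|V|^2V\otimes V+\frac14|V|^4\mathrm{Id}\), equation (\ref{polar}) gives on this set
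\[
T(u)=T_0(\nabla\vp_0)+T_0'(\nabla\vp_0)[\nabla\vartheta]+T_2(\nabla\vp_0)+O(R^{-4}\delta^{-2}).
\]
We insert this in the identity \(\int T(u):\nabla\mathbf X=0\). The remainder contributes \(O(R^{-4})\) by (\ref{X}). By (\ref{force}), the first term contributes \(2\pi\sum d_j\re(s_{j1}\dot a_j)=-\dot\cW_0\). Differentiating \(I\) along the diffeomorphisms \(x+t\mathbf X\) shows that the third term contributes \(\dot I-\int_D\Gamma(\nabla\vp_0)\cdot\nabla\zeta\).

The second term contributes \(\int_DV\cdot\nabla\vartheta\), where \(V=(\nabla\mathbf X+\nabla\mathbf X^T-\dv\mathbf X\,\mathrm{Id})\nabla\vp_0\). Since \(\vp_0\) and \(\dot\vp_0\) are harmonic, \(\dv V=\Delta\zeta\). For a function \(w\) with phase \(\vp_w\) and degree \(d_j\) about \(a_j\), set
\[
M_j(w,r)=\int_{\partial B_r(a_j)}\big((\vp_w-d_j\theta)\,\partial_r\dot h_j-\dot h_j\,J(w)\cdot\nu\big).
\]
Integrating by parts, and using \(\nabla\vartheta=G+J(u)-\nabla\vp_0\), we get
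\[
\int_DV\cdot\nabla\vartheta=\int_D\nabla\vartheta\cdot\nabla\zeta+\sum_j\int_{\partial B_{r_0}(a_j)}\vartheta\,\partial_r\zeta=\int_DG\cdot\nabla\zeta+\sum_jM_j(u,r_0).
\]
Altogether,
\begin{equation}\label{balance}
\dot\cW_0=\dot I+\int_D\big(G-\Gamma(\nabla\vp_0)\big)\cdot\nabla\zeta+\sum_jM_j(u,r_0)+O(R^{-4}).
\end{equation}
Outside the discs \(B_\ell(a_j)\) the integrand is \(O(R^{-2}\delta^{-4})\), which contributes \(O(R^{-4})\). On \(r=r_0\) both \(w_j\) and \(\dot h_j\) are \(O(R^{-2})\) in \(C^1\). So, regarding \(v_j\) as centred at \(a_j\), we have \(M_j(u,r_0)=M_j(v_j,r_0)+O(R^{-4})\). Green's formula and (\ref{normal}) give
\[
M_j(v_j,r_0)+\int_{A_j}G_j\cdot\nabla\dot h_j=M_j(v_j,\ell)=-2\pi\sum_{m=2}^3m\re(q_{jm}\dot s_{jm})+O(R^{-4}).
\]
Substituting in (\ref{balance}) and applying Lemmas \ref{quartic} and \ref{log}, we arrive at \(\dot\cA=(\log R)\dot\cB+O(R^{-4})\).
\end{proof}

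\section{The size of the core}\label{sec:size}

We now prove Proposition \ref{size} by showing that (\ref{redeq}) has no solutions with \(R\to\infty\). The first point is that the coefficient of the logarithm does not degenerate.

\begin{lemma}\label{strain}
The points \(y_n\) of Proposition \ref{reduced} satisfy \(\liminf R^4\cB(y_n)>0\).
\end{lemma}

\begin{proof}
Suppose not. Place the origin at a point of a closest pair, rescale by \(R\), and discard the points which escape to infinity along a subsequence. In the limit we obtain at least two distinct points with \(s_{j1}=s_{j2}=0\) for all \(j\). Let \(d_*\) be their total degree, and \(f=\sum d_j/(x-a_j)\). Near each pole \(f=d_j/(x-a_j)+O(|x-a_j|^2)\). The residue theorem for \(xf^2\) and \(x^2f^3\) gives
\[
\sum d_j^2=d_*^2,\qquad\sum d_j^3=d_*^3.
\]
The first identity forces \(|d_j|<|d_*|\) for all \(j\). Then \(|\sum d_j^3|<|d_*|^3\), a contradiction.
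\end{proof}

We call a set or function \emph{definable} if it is definable in \(\R_{\rm an}\), the real field with restricted analytic functions. This structure is o-minimal and polynomially bounded. We use cell decomposition, definable choice and uniform finiteness, for which we refer to \cite{vdDM}.

By a \emph{region} we mean a set \(\{(R,\Lambda):\Lambda>\Lambda_0,\ R>\Lambda^P\}\) with \(\Lambda_0,P\geq1\). Definable functions of one variable grow at most polynomially, so by cell decomposition every definable subset of the plane either contains a region or is disjoint from one.

We also need the preparation theorem \cite{Par,LR,vdDS}. It states that the domain of a definable function of \((R,\Lambda)\) splits into finitely many definable pieces, on each of which the function equals \(c(\Lambda)|R-c_1(\Lambda)|^\tau\) times a factor between \(1/2\) and \(2\), with \(c,c_1\) definable and \(\tau\in\mathbb Q\). A nonzero definable function of \(\Lambda\) is asymptotic to a multiple of a power. Hence a positive definable function on a region is comparable to a monomial \(R^\tau\Lambda^{\tau'}\) on a smaller region.

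\begin{proof}[Proof of Proposition \ref{size}]
If the proposition fails, Proposition \ref{reduced} applies. The idea is to replace \(\log R\) by an independent variable. Let \(\mathcal Z\) be the set of pairs \((y,\Lambda)\), with \(k\) in a small closed cube, such that
\[
\max_j|s_{j1}|\leq C_0R^{-3},\qquad\cB\geq C_0^{-1}R^{-4},\qquad|\dot\cA-\Lambda\dot\cB|\leq C_0R^{-4}\|\dot y\|\ \text{ for all }\dot y.
\]
This set is definable, since the differential of \(\cW_0\) is rational. If \(C_0\) is large, it contains \((y_n,\log R(a^n))\) for all large \(n\). Its image under \((y,\Lambda)\mapsto(R(a),\Lambda)\) therefore meets every region, and so contains one. By definable choice, there is a definable map \(y(R,\Lambda)\) on a region such that \((y(R,\Lambda),\Lambda)\in\mathcal Z\) and the minimal distance of \(y(R,\Lambda)\) is \(R\). After shrinking the region, this map is \(C^1\), and each \(|a_j-a_l|\) is comparable to a monomial.

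Consider a segment \([R,2R]\times\{\Lambda\}\) or \(\{R\}\times[\Lambda,2\Lambda]\) in the region. We claim that
\begin{equation}\label{length}
\int\|\dot y\|\leq C\quad\text{along the segment},
\end{equation}
with \(C\) independent of \(R\) and \(\Lambda\). By uniform finiteness, each real component of \(k\), \(a_j-a_l\) and \(s_{j1}\) has a bounded number of intervals of monotonicity on the segment. Its total variation is thus at most \(C\) times its supremum norm. Now \(k\) is bounded, \(s_{j1}=O(R^{-3})\), and \(|a_j-a_l|\) changes by a bounded factor on the segment. This proves (\ref{length}).

Let \(\Phi(R,\Lambda)=\cA(y(R,\Lambda))-\Lambda\cB(y(R,\Lambda))\). Fix a large \(\Lambda\), and put \(\Psi(R)=\Phi(R,\Lambda)-\Phi(R,2\Lambda)\) for large \(R\). By (\ref{length}) and the definition of \(\mathcal Z\),
\[
|\Psi(2R)-\Psi(R)|\leq CR^{-4},\qquad\Big|\Psi(R)-\int_\Lambda^{2\Lambda}\cB(y(R,t))\,dt\Big|\leq CR^{-4},
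\]
with \(C\) independent of \(\Lambda\). Since \(\cB=O(R^{-4})\), the second inequality shows that \(\Psi(R)\to0\) as \(R\to\infty\). Summing the first over \(R,2R,4R,\dots\), we get \(|\Psi(R)|\leq CR^{-4}\). But the second inequality also gives \(\Psi(R)\geq(\Lambda/C_0-C)R^{-4}\). These bounds are incompatible when \(\Lambda\) is large.
\end{proof}

\section{Computing the degree}\label{sec:degree}

In this section we prove Theorem \ref{main}. Fix \(R_0\) strictly larger than the bounds of Proposition \ref{size} for the degrees \(d_1,\dots,d_N\). Fix \(\sigma>0\) so that the discs \(B_{4\sigma}(b_j)\) are disjoint and contained in \(\Omega\) for all \(b\in\overline\cU\). We write \(\mathbf B_s=\bigcup_jB_s(b_j)\). Let \(\chi\) be a radial cutoff with values in \([0,1]\), equal to one in \(B_{\sigma/2}\) and supported in \(B_\sigma\).

We prescribe the centres of the vortices, and in exchange introduce multipliers \(\lambda\in(\R^2)^N\) through the weight
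\[
Q_\lambda(x)=\exp\sum_j\chi(x-b_j)\,\lambda_j\cdot(x-b_j).
\]
For \(b\in\overline\cU\), we seek \((u,\lambda)\) solving
\begin{equation}\label{aux}
\left\{\begin{aligned}
&-\Delta u+\kappa\mathbf 1_{\Omega\setminus\mathbf B_{3\sigma}}(u-U)=\eps^{-2}Q_\lambda(1-|u|^2)_+u\ \text{ in }\Omega',\qquad u=U\text{ on }\partial\Omega',\\
&\mathcal I_j(u):=\eps^{-3}\int_{B_\sigma(b_j)}(x-b_j)\big(\tfrac34-|u|\big)_+\,dx=0,\qquad j=1,\dots,N,
\end{aligned}\right.
\end{equation}
in each of the following two settings:
\begin{enumerate}[(A)]
\item \(\Omega'=\Omega\), \(U=U_b\) and \(\kappa\in[0,\infty)\). Here we put \(t=1\).
\item \(\Omega'=\mathbf B_{3\sigma}\), \(U=e^{i(d_j\theta_j+tH_j)}\) on the \(j\)th disc, \(t\in[0,1]\) and \(\kappa=0\).
\end{enumerate}
The maximum principle gives \(|u|\leq1\) for every solution. Let \(M=1+\max_j\max_{\overline\cU}|\nabla_{b_j}\cW|\). We count the solutions which satisfy
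\begin{equation}\label{open}
\max_j|\lambda_j|<M,\qquad|u|>\tfrac34\ \text{ on }\overline{\Omega'}\setminus\mathbf B_{R_0\eps},\qquad\re(u\overline U)>0\ \text{ on }\overline{\Omega'}\setminus\mathbf B_{2\sigma}.
\end{equation}
To this end, write \(u=\widetilde U+w\), where \(\widetilde U=(1-\sum_j\chi(\cdot-b_j))U\) and \(w\in C_0(\Omega';\C)\). Let \(\mathcal G_\kappa\) be the inverse of \(-\Delta+\kappa\mathbf 1_{\Omega\setminus\mathbf B_{3\sigma}}\) in \(\Omega'\) with Dirichlet conditions. The solutions of (\ref{aux}) are the zeros of
\[
F(w,\lambda)=\Big(w-\mathcal G_\kappa\big[\eps^{-2}Q_\lambda(1-|u|^2)_+u+\Delta\widetilde U\big],\ \mathcal I(u)\Big),
\]
which is a compact perturbation of the identity. Let \(\mathcal V\) be the bounded open set defined by (\ref{open}) and \(\|w\|_\infty<3\).

\begin{proposition}\label{degone}
For all small \(\eps\) and all \(b\in\overline\cU\), we have \(\deg(F,\mathcal V,0)=1\) in setting (A) with \(\kappa=0\).
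\end{proposition}

The proof rests on the following a priori estimate.

\begin{lemma}\label{apriori}
Let \((u,\lambda)\) solve (\ref{aux}) and satisfy (\ref{open}) with non-strict inequalities. If \(\eps\) is small, the inequalities are strict. Moreover, as \(\eps\to0\), we have \(u-U\to0\) in \(L^2(\Omega')\) and uniformly on \(\overline{\Omega'}\setminus\mathbf B_{2\sigma}\), and
\begin{equation}\label{lambda}
m_j\lambda_j+t\nabla_{b_j}\cW(b)=o(1)\quad\text{for some numbers }1\leq m_j\leq C.
\end{equation}
These statements are uniform in \(b\), \(\kappa\), \(t\) and the solution.
\end{lemma}

\begin{proof}
We argue along an arbitrary sequence with \(\eps\to0\), and assume that \(b\), \(t\) and \(\lambda\) converge. In setting (B) we translate the discs to make them independent of the sequence.

\emph{Step 1: energy bounds.} In \(D_\eps=\Omega'\setminus\mathbf B_{R_0\eps}\) we can write \(u=\rho e^{i\vartheta}U\), with \(\vartheta\) single valued, \(|\vartheta|\leq\pi/2\) outside \(\mathbf B_{2\sigma}\), and \(\vartheta=0\) on \(\partial\Omega'\). Let \(\vp_U\) be the phase of \(U\), \(\vp=\vp_U+\vartheta\), and \(\widetilde\kappa=\kappa\mathbf 1_{\Omega\setminus\mathbf B_{3\sigma}}\). Then
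\begin{gather}
-\dv(\rho^2\nabla\vartheta)+\widetilde\kappa\rho\sin\vartheta=-\dv\big((1-\rho^2)\nabla\vp_U\big),\label{ph}\\
-\Delta\rho+\rho|\nabla\vp|^2+\widetilde\kappa(\rho-\cos\vartheta)=\eps^{-2}Q_\lambda\rho(1-\rho^2).\label{mo}
\end{gather}
Set
\[
E_1=\int_{D_\eps}|\nabla\vartheta|^2+\widetilde\kappa\vartheta^2,\qquad E_2=\int_{D_\eps}|\nabla\rho|^2+\eps^{-2}(1-\rho^2)^2.
\]
Since \(\int_{D_\eps}|\nabla\vp_U|^4\leq C\eps^{-2}\), we have \(\int_{D_\eps}(1-\rho^2)|\nabla\vp_U|^2\leq CE_2^{1/2}\). We test (\ref{ph}) with \(\vartheta\) and (\ref{mo}) with \(1-\rho\). The terms on \(\partial\mathbf B_{R_0\eps}\) are bounded, because \(|\nabla u|\leq C/\eps\) there and neither \(J(u)\) nor \(\nabla\vp_U\) has any flux through these circles. Using \(\rho-\cos\vartheta\leq\vartheta^2/2\), we obtain
\[
E_1\leq C(1+E_2^{1/2}),\qquad E_2\leq C(1+E_2^{1/2}+E_1).
\]
Thus \(E_1+E_2\leq C\).

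\emph{Step 2: convergence.} Extend \(\vartheta\) to a bounded sequence in \(H_0^1(\Omega')\), and let \(\vartheta^*\) be its truncation at \(\pm\pi/2\). Test (\ref{ph}) with \(\zeta\vartheta^*\), where \(0\leq\zeta\leq1\) is a fixed cutoff vanishing near the limits of the points \(b_j\). The term containing \(\widetilde\kappa\) is nonnegative, so
\[
\limsup\int\zeta|\nabla\vartheta^*|^2\leq C\|\nabla\zeta\|_{L^2}.
\]
Points have zero capacity, so every weak limit of \(\vartheta\) vanishes. Hence \(u-U\to0\) in \(L^2\). By Lemma \ref{interior}, the convergence is smooth near \(\partial\mathbf B_{2\sigma}\).

Outside \(\mathbf B_{2\sigma}\), the function \(y=\re(u\overline U)\) takes values in \([0,1]\) and satisfies
\[
-\Delta y=\eps^{-2}(1-\rho^2)y+\widetilde\kappa(1-y)-|\nabla\vp_U|^2y-2\nabla\vp_U\cdot\nabla\im(u\overline U).
\]
So \(-\Delta(1-y)\) is bounded above by a function with bounded \(L^2\) norm. This remains true when \(1-y\) is extended by zero across \(\partial\Omega'\). For any disc \(B_s(x)\) disjoint from \(\mathbf B_{2\sigma}\), it follows that \(1-y(x)\) is at most its mean over \(B_s(x)\) plus \(Cs\). Therefore \(y\to1\) uniformly on \(\overline{\Omega'}\setminus\mathbf B_{2\sigma}\). The last two inequalities in (\ref{open}) are thus strict on this set.

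\emph{Step 3: the cores.} Let \(x_\eps\in B_{2\sigma}(b_j)\) with \(|x_\eps-b_j|\geq R_0\eps\). Suppose first that \(|x_\eps-b_j|/\eps\to\infty\). Up to a dilation, any limit of \(u(x_\eps+\eps\,\cdot)\) solves (\ref{entire}), has finite potential energy by Step 1, and has no zeros. It is constant by (\ref{bmr}), so \(|u(x_\eps)|\to1\).

Suppose next that \((x_\eps-b_j)/\eps\to x_*\), so that \(|x_*|\geq R_0\). A subsequence of \(u(b_j+\eps\,\cdot)\) converges to some \(v\in\cS_{d_j}\) with \(\int x(\frac34-|v|)_+=0\). The function \(v\) has a zero, so the origin lies in the convex hull of \(\{|v|\leq3/4\}\). By Proposition \ref{size} and the choice of \(R_0\), this set is contained in the open disc \(B_{R_0}\). Hence \(|v(x_*)|>3/4\). In both cases \(|u(x_\eps)|>3/4\) for small \(\eps\).

\emph{Step 4: the multipliers.} Let \(e_\eps=(1-|u|^2)^2/(4\eps^2)\). In \(B_{2\sigma}(b_j)\), the stress tensor with potential \(Q_\lambda e_\eps\) has divergence \(-e_\eps\nabla Q_\lambda\). By Step 2, (\ref{force}) and (\ref{gradW}),
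\[
t\nabla_{b_j}\cW(b)+\int_{B_\sigma(b_j)}e_\eps\nabla Q_\lambda=o(1).
\]
Testing (\ref{mo}) with a fixed cutoff bounds the integral of \(\eps^{-2}(1-\rho^2)\) over \(\mathbf B_\sigma\setminus\mathbf B_{\sigma/2}\). Since \(\rho\to1\) uniformly there by Step 3, the integral of \(e_\eps\) over this set tends to zero. This gives (\ref{lambda}) with \(m_j=\int_{B_{\sigma/2}(b_j)}Q_\lambda e_\eps\). These numbers are bounded by Step 1, and \(\liminf m_j\geq\pi d_j^2/2>1\) by (\ref{bmr}) and Fatou's lemma. In particular \(|\lambda_j|\leq M-1+o(1)\).
\end{proof}

The next lemma locates the radial solutions in a disc; compare \cite{HH}.

\begin{lemma}\label{radial}
Let \(f(r)e^{id\theta}\) solve \(S(u)=0\) in \(B_s\), with \(f\) complex valued and \(f(s)=1\). Then \(f\) is real and \(f>f_d\) on \((0,s]\).
\end{lemma}

\begin{proof}
The function \(f\) is a regular solution of a linear equation with real coefficients. Such solutions form a one-dimensional space, so \(f\) is real. The quotient \(h=f/f_d\) extends to \(r=0\) and satisfies
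\[
(rf_d^2h')'=rf_d^4\,h(h^2-1).
\]
Since \(rf_d^3\) is increasing, the function \(\frac12f_d^{-2}h'^2-\frac14(1-h^2)^2\) is nonincreasing. Its first term vanishes at \(r=0\). So if \(|h(0)|<1\) then \(|h|<1\) throughout, while if \(|h(0)|=1\) then \(h\) is constant. Both possibilities contradict \(h(s)>1\). Thus \(|h(0)|>1\). The equation then shows that \(|h|\) is increasing, and so \(h>1\).
\end{proof}

We also use the following classical fact \cite{IV,Rabier}. Suppose that \(S^1\) acts continuously by linear isometries on a Banach space, and that an equivariant compact perturbation of the identity has no zero on the boundary of a bounded invariant open set. Then its Leray-Schauder degree equals the degree of its restriction to the fixed subspace.

\begin{proof}[Proof of Proposition \ref{degone}]
Let \(\mathcal G_\infty\) be the Dirichlet inverse of \(-\Delta\) in \(\mathbf B_{3\sigma}\), followed by extension by zero. We claim that \(\mathcal G_\kappa\to\mathcal G_\infty\) in operator norm on \(L^\infty(\Omega)\). The difference is a positive operator, so it suffices to apply it to the constant \(1\). Given \(s>0\), take a smooth function equal to \(\mathcal G_\infty1+2s\) in \(\mathbf B_{3\sigma}\) and lying between \(s\) and \(3s\) elsewhere. For large \(\kappa\) it is a supersolution for \(\mathcal G_\kappa1\). Hence \(\mathcal G_\kappa1\leq\mathcal G_\infty1+3s\), which proves the claim.

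We now let \(\kappa\) increase from \(0\) to \(\infty\) in setting (A). At \(\kappa=\infty\), the reduction property of the degree allows us to restrict to functions \(w\) supported in \(\overline{\mathbf B_{3\sigma}}\). This is setting (B) with \(t=1\). We then let \(t\) decrease to \(0\). By Lemma \ref{apriori} and the bound \(\|w\|_\infty\leq2\), no zero meets \(\partial\mathcal V\) during either deformation. The degree is therefore unchanged.

At \(t=0\), the map \(F\) and the set \(\mathcal V\) respect the circle action
\[
w(b_j+x)\mapsto e^{id_j\tau}w(b_j+e^{-i\tau}x),\qquad\lambda_j\mapsto e^{i\tau}\lambda_j.
\]
The fixed subspace consists of the pairs with \(\lambda=0\) and \(u=f(r)e^{id_j\theta_j}\) on the \(j\)th disc. On this subspace \(F\) is the identity minus a compact map with bounded range, so its degree on a large ball is one. Since \(f_{d_j}>3/4\) on \([R_0,\infty)\), Lemma \ref{radial} shows that all its zeros lie in \(\mathcal V\). The proposition follows by excision.
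\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take setting (A) with \(\kappa=0\), and regard \(b\) as an unknown. On the bounded open set of triples \((w,\lambda,b)\) with \(b\in\cU\) and \((w,\lambda)\in\mathcal V\), consider the homotopy
\[
\big(F(w,\lambda),\ (1-s)\lambda-s\nabla\cW(b)\big),\qquad s\in[0,1].
\]
At a zero in the closure of this set, (\ref{lambda}) gives \(((1-s)/m_j+s)\nabla_{b_j}\cW(b)=o(1)\). Hence \(\nabla\cW(b)=o(1)\), and \(b\notin\partial\cU\) for small \(\eps\). Together with Lemma \ref{apriori}, this shows that the homotopy is admissible.

At \(s=1\) the second component depends only on \(b\). Approximate it by a map with nondegenerate zeros, and apply excision and the product formula at each zero. By Proposition \ref{degone}, the degree equals \(\deg(-\nabla\cW,\cU,0)\neq0\).

There is therefore a zero at \(s=0\). It has \(\lambda=0\) and \(|u|\leq1\), so \(u\) solves (\ref{GL}). Assertion (i) follows from (\ref{open}), and assertion (ii) from Lemmas \ref{apriori} and \ref{interior}. For a nondegenerate critical point, we take \(\cU\) to be a small ball around it.
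\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By conjugation we may assume that \(d>0\). After a conformal map onto the unit disc, the renormalized energy takes the form
\[
\cW(b)=-\pi\sum_{j\neq l}d_jd_l\log|b_j-b_l|-\pi\sum_{j,l}d_jd_l\log|1-b_j\overline b_l|+\text{a function smooth up to the boundary}.
\]
For \(N=1\) the gradient points outwards near the boundary, so it has degree one. Theorem \ref{main} gives the first assertion.

Now fix \(N\) and the degrees. Replacing \(g\) by \(ge^{ih}\), with \(h\) a harmonic polynomial of degree at most \(N\), adds \(h\) to each \(H_j\). The vectors \(\nabla h(b_1),\dots,\nabla h(b_N)\) can be prescribed freely. By (\ref{gradW}) and Sard's theorem, \(\cW\) is a Morse function for almost every such \(h\). The absence of degenerate critical points in a given compact subset of \(\mathcal C_N\) is thus a dense condition on \(g\), and it is clearly open. So, for a residual set of \(g\), the function \(\cW\) is Morse for every choice of \(N\) and the degrees. Assertion (i) follows from Theorem \ref{main} and the result of \cite{BBH} recalled in the introduction.

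If all \(d_j\) are positive, the formula above shows that \(\cW\) is proper and bounded below. The Betti numbers of \(\mathcal C_N\) sum to \(N!\) \cite{Arnold}, so \(\cW\) has at least \(N!\) critical points. Two of them give the same map \(U_b\) only if they differ by a permutation of points with equal degrees. Each partition of \(d\) therefore gives at least as many distinct limits as it has distinct orderings. There are \(2^{d-1}\) ordered partitions of \(d\), which proves (ii).
\end{proof}

\end{document}
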